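\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{convention}{Convention}

\newcommand{\cat}{\mathrm{CAT(0)}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}

\title{Short actions and the JSJ decomposition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an algorithm that computes a JSJ decomposition over cyclic subgroups of a finitely presented torsion-free group, with no assumption of hyperbolicity or acylindricity. It requires only solutions to the word problem and to the problem of deciding whether two elements generate a cyclic subgroup, and it halts whenever ascending chains of cyclic subgroups stabilise. In particular, it applies to all compact nonpositively curved cube complexes, all free-by-cyclic groups and all finitely presented torsion-free groups of integer matrices. The main step is a finite certificate, made of linear inequalities between lengths, for the absence of a cyclic splitting.
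\end{abstract}

\maketitle

\section{Introduction}

Rips and Sela \cite{RS97} proved that a single graph of groups encodes all the ways in which a finitely presented one-ended group splits over cyclic subgroups. This \emph{JSJ decomposition} (Definition~\ref{def_jsj}) extends the one found by Sela for hyperbolic groups \cite{Sela} and is modelled on the torus decomposition of a 3-manifold. The latter can be found by normal surface theory \cite{JT}. For groups, the general algorithms available so far depend on some form of negative curvature.

In this article we show that negative curvature is not needed. We compute the JSJ decomposition from a presentation and from solutions to two elementary decision problems (Theorem~\ref{thm_main_intro}).

Our starting point is the work of Suraj Krishna \cite{Krishna}, who computes the JSJ decomposition of a \emph{tubular graph of graphs}, a special kind of nonpositively curved square complex, when its fundamental group is hyperbolic. As an application of our main result, we can do this for every compact nonpositively curved cube complex, in any dimension and whether or not its fundamental group is hyperbolic (Corollary~\ref{cor_intro}).

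\subsection{JSJ decompositions}
We follow the terminology of Guirardel and Levitt \cite{GL}. The trivial group counts as cyclic. A \emph{cyclic tree} for a group $G$ is a simplicial tree on which $G$ acts minimally, without inversions and with cyclic edge stabilisers. A subgroup is \emph{elliptic} in a tree if it fixes a point, and \emph{universally elliptic} if it is elliptic in every cyclic tree. A tree $U$ \emph{dominates} $U'$ if its vertex stabilisers are elliptic in $U'$.

\begin{defn}[JSJ decomposition]\label{def_jsj}
A cyclic tree is \emph{universally elliptic} if its edge stabilisers are. A \emph{JSJ tree} is a universally elliptic cyclic tree that dominates all universally elliptic cyclic trees. Its quotient graph of groups is a \emph{JSJ decomposition} of $G$.
\end{defn}

Every finitely presented group has a JSJ tree, and any two have the same elliptic subgroups \cite{GL}.

\begin{defn}
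A group is \emph{tame} if it is torsion-free and every ascending chain of cyclic subgroups stabilises. The \emph{cyclicity problem} asks whether two given words generate a cyclic subgroup.
\end{defn}

Our main result is as follows.

\begin{theorem}[Theorem~\ref{thm_main}]\label{thm_main_intro}
There is an algorithm that takes a finite presentation of a tame group $G$, together with solutions to its word problem and its cyclicity problem, and returns a JSJ decomposition of $G$.
\end{theorem}

Most of the work goes into the following theorem.

\begin{theorem}[Theorem~\ref{thm_split}]\label{thm_split_intro}
There is an algorithm that takes the same input, together with a finite family $\HH$ of finitely generated subgroups, and decides whether $G$ splits over a cyclic subgroup relative to $\HH$.
\end{theorem}

Every torsion-free $\cat$ group is tame and has solvable word and cyclicity problems. In many cases the two solutions can be read off a natural description of the group.

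\begin{cor}[Section~\ref{sec_examples}]\label{cor_intro}
There are algorithms that return a JSJ decomposition of $G$ from any one of the following inputs:
\begin{enumerate}
\item a finite connected nonpositively curved cube complex with fundamental group $G$;
\item an automorphism of a finitely generated free group with mapping torus $G$;
\item a finite presentation of a torsion-free group $G$ and a faithful representation $G\to\GL_n(\Z)$.
\end{enumerate}
\end{cor}

JSJ decompositions of various kinds were computed by Kharlampovich and Myasnikov for limit groups \cite{KM}, by Dahmani and Guirardel \cite{DGu} and Barrett \cite{Barrett} for hyperbolic groups, and by Dahmani and Groves \cite{DGr} and Dahmani and Touikan \cite{DT} for classes of relatively hyperbolic groups. There are also results for particular families, such as right-angled Artin groups \cite{Clay}, two-generator one-relator groups \cite{GKL} and certain graphs of groups with cyclic edge groups \cite{ACK}. Wilton \cite{Wilton} has analysed free and cyclic splittings of cubulated groups by means of Whitehead complexes.

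The closest result in generality is due to Touikan \cite{Touikan}. Given a solution to the word problem in a finitely presented group without 2-torsion, he detects free splittings and, more generally, geometric splittings that are acylindrical with a prescribed constant. Cyclic splittings of $\cat$ groups are often not acylindrical, as $F_2\times\Z$ already shows, and this is the main difficulty we have to overcome.

Unlike \cite{Krishna}, we obtain no bound on the running time. We now outline the proof.

\subsection{Length functions and short actions}
If $G$ splits, a search through presentations will discover this. The problem is to certify that $G$ does not split.

Suppose that $G$ acts on a cyclic tree. Choose a base point $x$ and twist the action by an automorphism, so that the generators move $x$ as little as possible. The numbers $d(x,gx)$ then satisfy a list of piecewise linear conditions, which can be enumerated from our input. Whether finitely many of them have a real solution is decidable, and a finite list with no solution is the certificate we seek.

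If no certificate exists, then all the conditions can be satisfied at once in an ultrapower $\Lambda$ of $\R$. This gives an action on a $\Lambda$-tree, which we call a \emph{short action}. The algorithm halts because of the following result.

\begin{prop}[Proposition~\ref{prop_short_splits}]
A finitely generated tame group with a short action splits over a cyclic subgroup.
\end{prop}

\subsection{Shortening}
Discarding infinitesimal distances turns a short action into an action on a real tree, to which Guirardel's version \cite{Gui} of the Rips theory \cite{BF} applies. Arc stabilisers in the real tree need not be cyclic, and it may contain pieces modelled on Seifert fibred spaces. Such pieces only give splittings over groups like $\Z^2$. We exclude them with the shortening argument of Rips and Sela \cite{RS94}. For simplicial pieces the shortening is infinitesimal, which is why we keep the $\Lambda$-tree.

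Proving that a search halts by passing to a limiting real tree is an idea we take from Dahmani and Groves \cite{DGr}. Their search solves equations in the group. Ours only solves linear inequalities, so it needs no geometric assumption.

\subsection{Obtaining a JSJ tree}
Theorem~\ref{thm_split_intro} lets us find a decomposition whose vertex groups cannot be split any further. Such a decomposition cuts the surfaces of the JSJ decomposition into pairs of pants and M\"obius bands. As in the last step of \cite{Krishna}, it then remains to recognise the superfluous edges and collapse them. This is done in Section~\ref{sec_jsj}.

\section{The setup}

\begin{convention}
Until the end of Section~\ref{sec_algorithm}, $G$ is a tame group with a finite generating set $S$, and $\HH$ is a finite family of finitely generated subgroups. The pair $(G,\HH)$ \emph{splits} if there is a cyclic tree, other than a point, in which each member of $\HH$ is elliptic. Otherwise it is \emph{rigid}. We write $\Aut(G,\HH)$ for the group of automorphisms of $G$ that agree with an inner automorphism on each member of $\HH$.
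\end{convention}

\subsection{$\Lambda$-trees}
Let $\Lambda$ be an ordered field. A subtree of a $\Lambda$-tree is \emph{linear} if it is isometric to a convex subset of $\Lambda$. We use the following facts from Chapters 2 and 3 of \cite{Chiswell}.

\begin{fact}\label{fact_length}
Given $\ell\colon G\to\Lambda$, put $c(g,h)=\frac12\big(\ell(g)+\ell(h)-\ell(g^{-1}h)\big)$. There is an action of $G$ on a $\Lambda$-tree, spanned by the orbit of a point $x$, with $\ell(g)=d(x,gx)$ if and only if
\[
\ell(1)=0,\qquad \ell(g)=\ell(g^{-1}),\qquad c(g,h)\geq\min\{c(g,k),c(h,k)\}\qquad\text{for all } g,h,k\in G.
\]
\end{fact}

\begin{fact}\label{fact_axis}
Put $\|g\|=\max\{0,\ell(g^2)-\ell(g)\}$. If $\|g\|=0$, then $g$ fixes a point. Otherwise $g$ is \emph{hyperbolic}: it has no fixed point, and it translates by $\|g\|$ a linear subtree, its \emph{axis}, which contains every $g$-invariant linear subtree. An element commuting with a hyperbolic element $g$ acts on the axis of $g$ as a translation. Commuting hyperbolic elements have the same axis.
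\end{fact}

\subsection{Graphs of actions}
Let $G$ act minimally on a real tree $T$. An \emph{arc} is a compact segment that is not a point, and $G_J$ denotes the pointwise stabiliser of an arc $J$. The arc $J$ is \emph{stable} if $G_{J'}=G_J$ for every arc $J'\subset J$.

A decomposition of $T$ as a \emph{graph of actions} is a $G$-invariant family of closed nondegenerate subtrees, called \emph{pieces}, such that distinct pieces share at most one point and every arc is covered by finitely many pieces. Its \emph{skeleton} is the bipartite graph whose vertices are the pieces and the points lying in at least two pieces, with edges given by containment. The skeleton is a tree, and its quotient by $G$ is finite \cite[Section 1]{Gui}.

Let $Y$ be a piece, $V$ its stabiliser and $K$ the kernel of the action of $V$ on $Y$. The piece is
\begin{enumerate}
\item \emph{simplicial} if $V$ acts simplicially on $Y$;
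\item \emph{axial} if $Y$ is a line on which $V/K$ acts as a finitely generated group with dense orbits;
\item \emph{of Seifert type} if $V/K$ is the fundamental group of a compact 2-orbifold with only conical singularities, possibly with boundary, and $Y$ is dual to an arational measured foliation on it.
\end{enumerate}
A piece of Seifert type that is a line will be regarded as axial.

\begin{theorem}[{\cite[Theorem 5.1]{Gui}}]\label{thm_guirardel}
Let $G$ act minimally and nontrivially on a real tree $T$, with each member of $\HH$ fixing a point. Assume that
\begin{enumerate}
\item for every decreasing sequence of arcs whose lengths tend to zero, the sequence of stabilisers is eventually constant, and
\item the stabiliser of every unstable arc is finitely generated and is not conjugate to a proper subgroup of itself.
\end{enumerate}
Then either $G$ splits relative to $\HH$ over the stabiliser of an unstable arc or of an infinite tripod, or $T$ is a graph of actions whose pieces are simplicial, axial or of Seifert type.
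\end{theorem}

\begin{remark}
Allowing mirrors in the orbifold would change nothing. A mirror transverse to the foliation forces compact leaves, by Poincar\'e recurrence. Mirrors tangent to the foliation can be cut off along a boundary-parallel curve of measure zero.
\end{remark}

\section{Length functions and short actions}

We introduce one variable $\ell(g)$ for each $g\in G$ and impose the conditions below. The first says that $\ell(g)=d(x,gx)$ for an action on a tree with base point $x$. The others refer to that action.

\begin{enumerate}
\item[(C1)] $\ell$ satisfies the relations of Fact~\ref{fact_length}.
\item[(C2)] $\sum_{s\in S}\ell(s)=1$, and $\sum_{s\in S}d(p,sp)\geq1$ for every $s_0\in S$ and every $p\in[x,s_0x]$.
\item[(C3)] $\sum_{s\in S}\ell(\tau(s))\geq 1$ for every $\tau\in\Aut(G,\HH)$.
\item[(C4)] $\|h\|=0$ for every element $h$ of a member of $\HH$.
\item[(C5)] If $\langle g,h\rangle$ is not cyclic and $s\in S$, then at most one point of $[x,sx]$ is fixed by both $g$ and $h$.
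\item[(C6)] If the commutator $[g,h]$ is nontrivial and commutes with $g$ and $h$, then $\|g\|=0$.
\end{enumerate}

Let $p$ be the point of $[x,sx]$ at distance $t$ from $x$. Then $d(p,gp)$ is a piecewise linear function of $t$ and of the distances between $x$, $sx$, $gx$ and $gsx$, and this function is the same in all $\Lambda$-trees. So each instance of (C1)--(C6) is a first-order formula in the language of ordered fields, involving finitely many of the variables. We denote the set of all these formulas by $\mathcal C(G,\HH)$.

\begin{defn}
Fix a nonprincipal ultrapower $\Lambda$ of $\R$. A \emph{short action} of $(G,\HH)$ is an action on a $\Lambda$-tree, spanned by the orbit of a base point, whose length function satisfies $\mathcal C(G,\HH)$.
\end{defn}

\begin{lemma}\label{lemma_sound}
If $(G,\HH)$ splits, then $\mathcal C(G,\HH)$ has a real solution.
\end{lemma}

\begin{proof}
Let $U$ be a cyclic tree witnessing the splitting, with edges of length one. The function $p\mapsto d(p,gp)$ is affine on each edge. Hence $\sum_s d(p,\tau(s)p)$, for $p\in U$ and $\tau\in\Aut(G,\HH)$, has a minimum, which is a positive integer. Precompose the action with a minimising $\tau$, let $x$ be a minimising point, and rescale so that the minimum is $1$. Conditions (C1)--(C5) then hold.

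For (C6), suppose that $g$ is hyperbolic. The element $hgh^{-1}$ commutes with $g$, so $h$ preserves the axis of $g$. Thus $\langle g,h\rangle$ acts on a simplicial line with cyclic kernel, and it has Hirsch length at most two. But it is a torsion-free nonabelian nilpotent group, so its Hirsch length is at least three.
\end{proof}

\begin{lemma}\label{lemma_compact}
If every finite subset of $\mathcal C(G,\HH)$ has a real solution, then $(G,\HH)$ has a short action.
\end{lemma}

\begin{proof}
List the formulas, and let $\ell_n$ be a real solution of the first $n$ of them. By \L o\'s's theorem, the sequence $(\ell_n)$ defines a solution in $\Lambda$. Now apply Fact~\ref{fact_length}.
\end{proof}

The goal of the next two sections is the following result.

\begin{prop}\label{prop_short_splits}
If $(G,\HH)$ has a short action, then it splits.
\end{prop}

\section{Arc stabilisers}

Fix a short action on a $\Lambda$-tree $\TT$ with base point $x$. The translates of the segments $[x,sx]$ cover $\TT$, and each segment of $\TT$ is covered by finitely many of them. This has two consequences. First, every distance in $\TT$ is bounded by an integer. Second, by (C5), two elements that fix a common nondegenerate segment generate a cyclic group.

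Identifying points of $\TT$ at infinitesimal distance gives a real tree $T$ with a $G$-action. Let $\bar x$ be the image of $x$. By (C4) and Serre's lemma, each member of $\HH$ fixes a point of $T$.

\begin{lemma}\label{lemma_minimal}
The action on $T$ is minimal and nontrivial.
\end{lemma}

\begin{proof}
By (C2), $T$ is not a point. Since $T$ is spanned by the orbit of $\bar x$, it suffices to show that every nonempty invariant subtree $T_0$ contains $\bar x$. Suppose not, and let $\delta$ be the direction at $\bar x$ that contains $T_0$.

If $g\bar x\neq\bar x$, then $[\bar x,g\bar x]$ starts in the direction $\delta$, since otherwise $g\bar x$ would be farther from $T_0$ than $\bar x$ is. Applying this to $g=s$ and $g=s^{-1}$, we see that moving $\bar x$ slightly in the direction $\delta$ decreases the displacement of every $s\in S$ that does not fix $\bar x$. A generator that fixes $\bar x$ preserves $\delta$, so it fixes an initial segment in that direction. We thus find a point of some $[\bar x,s_0\bar x]$ with total displacement less than $1$, contradicting (C2).
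\end{proof}

\begin{lemma}\label{lemma_centre}
Let $E\leq G$ preserve a nondegenerate linear subtree of $\TT$ and act on it by translations, with translation homomorphism $\theta\colon E\to\Lambda$. Then $\ker\theta$ is cyclic, and the image under $\theta$ of the centre of $E$ contains $4\,\theta(E)$.
\end{lemma}

\begin{proof}
Any two elements of $N=\ker\theta$ generate a cyclic group. So $N$ is an ascending union of cyclic groups, and it is cyclic because $G$ is tame. Its centraliser $E_0$ in $E$ has index at most two.

We claim that $E_0$ is abelian. If $g,h\in E_0$ do not commute, then $[g,h]$ is a nontrivial element of $N$, so it commutes with $g$ and $h$. By (C6), $\|g\|=0$, and therefore $g\in N$. But then $g$ commutes with $h$, a contradiction.

If $E=E_0$, we are done. Otherwise choose $a\in E\setminus E_0$. For $g\in E$, the element $z=g^2\cdot ag^2a^{-1}$ lies in $E_0$, and it commutes with $a$ because $a^2\in E_0$. So $z$ is central, and $\theta(z)=4\theta(g)$.
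\end{proof}

Given an arc $J\subset T$, lift its endpoints to $\TT$ and join the lifts by a segment. Let $J^\circ$ be the set of points of this segment that map to the interior of $J$. Changing the lifts alters the segment only at infinitesimal distance from its ends, so $J^\circ$ depends only on $J$. It is a linear subtree, and it lies in every segment of $\TT$ whose image contains $J$. The group $G_J$ acts on $J^\circ$ by infinitesimal translations. We write $\theta_J\colon G_J\to\Lambda$ for the resulting homomorphism.

\begin{lemma}\label{lemma_arcs}
If $\theta_J=0$, then $G_J$ is cyclic. If $\theta_J\neq0$, then $J$ is stable. The stabiliser of a nondegenerate tripod in $T$ is cyclic.
\end{lemma}

\begin{proof}
The first statement is part of Lemma~\ref{lemma_centre}.

Suppose that $\theta_J(g)\neq0$, and let $J'\subset J$ be an arc. By Lemma~\ref{lemma_centre}, $G_{J'}$ has a central element $z$ that is hyperbolic in $\TT$. The axis of $z$ equals the axis of $g$, so it contains $J^\circ$. Each element of $G_{J'}$ translates this axis by an infinitesimal amount, and hence fixes $J$. So $J$ is stable.

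Finally, suppose that $g$ fixes a tripod, and let $J$ and $J'$ be two different unions of two of its legs. If $g$ were hyperbolic in $\TT$, then its axis would contain both $J^\circ$ and $J'^\circ$. This is impossible, as the axis is linear. So the stabiliser of the tripod lies in the cyclic group $\ker\theta_J$.
\end{proof}

\begin{cor}\label{cor_alternative}
Either $(G,\HH)$ splits, or $T$ is a graph of actions whose pieces are simplicial, axial or of Seifert type.
\end{cor}

\begin{proof}
We check the hypotheses of Theorem~\ref{thm_guirardel}. In a decreasing sequence of arcs, either some arc is stable or all the stabilisers are cyclic. In both cases the stabilisers are eventually constant. The stabiliser of an unstable arc is cyclic. If it were conjugate to a proper subgroup of itself, then iterating the inverse conjugation would give a strictly ascending chain of cyclic subgroups.

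So the theorem applies. By Lemma~\ref{lemma_arcs}, the splitting in its first alternative is over a cyclic group.
\end{proof}

\section{Shortening}

In this section we assume that $T$ is a graph of actions as in Corollary~\ref{cor_alternative}, and we examine each type of piece. The arguments are variants of those in \cite{RS94} (see also \cite{WR}). We give the details because the kernels of our pieces may be infinite, and because one of the gains in length is infinitesimal.

\subsection{Simplicial pieces}

\begin{lemma}\label{lemma_simplicial}
If some piece is simplicial, then $(G,\HH)$ splits.
\end{lemma}

\begin{proof}
Choose an arc $I$ inside an edge of the piece, avoiding the midpoint of the edge, the orbit of $\bar x$ and all other pieces. Choose it so that distinct translates of $I$ are disjoint. Collapse each component of the complement of the interiors of these translates to a point. The result is a simplicial tree $U$ with one orbit of edges and edge stabiliser $G_I$. The action on $U$ is minimal by Lemma~\ref{lemma_minimal}, and the members of $\HH$ are elliptic. By Lemma~\ref{lemma_arcs}, it suffices to show that $\theta_I=0$.

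Suppose not. By Lemma~\ref{lemma_centre}, $G_I$ has a central element that translates $I^\circ$ by an infinitesimal $\eta>0$. Use it to assign to each oriented edge $e$ of $U$ an element $z_e$ of its stabiliser, so that
\[
z_{\bar e}=z_e^{-1},\qquad z_{ge}=gz_eg^{-1},
\]
and $z_e$ translates the corresponding translate of $I^\circ$ by $\eta$ in the direction opposite to $e$.

Let $v\in U$ be the image of $\bar x$. For $g\in G$, let $e_1,\dots,e_m$ be the edges of $[v,gv]$ in order, and put
\[
\tau(g)=z_{e_1}\cdots z_{e_m}\,g.
\]
This is the usual formula for a Dehn twist along the edge of $U/G$. In particular, $\tau$ is an automorphism that agrees with an inner automorphism on each vertex stabiliser. So $\tau\in\Aut(G,\HH)$.

The segment $[x,gx]\subset\TT$ contains the translates of $I^\circ$ corresponding to $e_1,\dots,e_m$. Choose a point $p_i$ in the $i$th of these. Then $z_{e_i}$ moves $p_i$ a distance $\eta$ along $[x,gx]$ towards $x$. By the triangle inequality,
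\[
d(x,\tau(g)x)\leq d(x,z_{e_1}p_1)+d(p_1,z_{e_2}p_2)+\dots+d(p_{m-1},z_{e_m}p_m)+d(p_m,gx)=d(x,gx)-m\eta .
\]
Some generator has $m\geq1$. Hence $\sum_s\ell(\tau(s))<1$ in $\Lambda$, contradicting (C3).
\end{proof}

\subsection{Shrinkable pieces}

\begin{defn}\label{def_shrinkable}
A piece $Y$, with stabiliser $V$ and kernel $K$, is \emph{shrinkable} if the following hold.
\begin{enumerate}
\item Each element of $V\setminus K$ fixes at most one point of $Y$.
\item Every orbit of the centraliser of $K$ in $V$ is dense in $Y$.
\item For every finite $B\subset V$ and every real $\varepsilon>0$, there are $y\in Y$ and $\sigma\in\Aut(V)$ such that $d(y,\sigma(b)y)<\varepsilon$ for all $b\in B$. Moreover, $\sigma$ is the identity on $K$ and agrees with an inner automorphism of $V$ on the stabiliser of each point of $Y$.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop_shrinkable}
No piece is shrinkable.
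\end{prop}

\begin{proof}
Suppose that $Y$ is shrinkable. Enlarge the set of point vertices of the skeleton by adding the orbit of $\bar x$ and the orbit of one fixed point of each member of $\HH$. The result is still a tree with finite quotient. The distance in $T$ between two point vertices is a sum over the pieces on the geodesic joining them in the skeleton: each piece contributes the distance between its entry and exit points.

Let $P\subset Y$ be the set of point vertices adjacent to $Y$, and let $p_1,\dots,p_r$ represent its $V$-orbits. Write the passages of all the segments $[\bar x,s\bar x]$, $s\in S$, through translates of $Y$ as translates of segments $[a_i,a_i']$ with $a_i,a_i'\in P$, for $1\leq i\leq m$. The translates of the segments $[\bar x,s\bar x]$ cover $T$, so
\[
D=\sum_{i=1}^m d(a_i,a_i')>0 .
\]
Choose a finite set $B\subset V$ such that each $a_i$ and $a_i'$ has the form $bp_j$ with $b\in B$. Whenever the stabiliser of $p_j$ in $V$ is larger than $K$, include in $B$ an element $b_j\notin K$ that fixes $p_j$. Take $\sigma$ and $y$ as in Definition~\ref{def_shrinkable}, with $\varepsilon<D/4m$.

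For each $j$, we choose $v_j\in V$ such that $\sigma$ agrees with conjugation by $v_j$ on the stabiliser of $p_j$, and $d(y,v_jp_j)<\varepsilon$. If the stabiliser is $K$, this is possible by (2). Otherwise take any $v_j$ given by (3). Then $v_jp_j$ is the only fixed point of $\sigma(b_j)$ in $Y$, so $d(y,v_jp_j)=\frac12d(y,\sigma(b_j)y)<\varepsilon$. Now define $f\colon P\to P$ by $f(vp_j)=\sigma(v)v_jp_j$. All the points $f(a_i)$ and $f(a_i')$ lie within $2\varepsilon$ of $y$.

The data $(\sigma,v_1,\dots,v_r)$ define an automorphism of the graph of groups of the skeleton, which is the identity on the underlying graph and on all other vertex groups \cite{Bass}. This gives $\tau\in\Aut(G)$ and a $\tau$-equivariant automorphism $\Phi$ of the skeleton. On the neighbours of a vertex $gY$, the map $\Phi$ has the form $g'\circ f\circ g^{-1}$ with $g'\in G$. On the neighbours of any other vertex, it agrees with an element of $G$. The automorphism $\tau$ agrees with an inner automorphism on the stabiliser of each point vertex, so $\tau\in\Aut(G,\HH)$. After composing with an inner automorphism, we may assume that $\Phi(\bar x)=\bar x$. Then
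\[
\sum_{s\in S} d(\bar x,\tau(s)\bar x)=1-D+\sum_{i=1}^m d\big(f(a_i),f(a_i')\big)\leq 1-D+4m\varepsilon<1,
\]
contradicting (C3).
\end{proof}

\subsection{Axial pieces}

\begin{lemma}\label{lemma_axial}
Every axial piece is shrinkable.
\end{lemma}

\begin{proof}
Condition (1) is clear. Let $V^+\leq V$ be the subgroup that preserves the orientation of $Y$. The quotient $V^+/K$ is a dense group of translations, which we identify with $\Z^k$, where $k\geq2$. Write $\bar v$ for the image of $v\in V^+$ in $\Z^k$.

The union of the sets $J^\circ$, over all arcs $J\subset Y$, is a linear subtree of $\TT$ on which $V^+$ acts by translations. By Lemma~\ref{lemma_centre}, the image of the centre $Z$ of $V^+$ contains $4\Z^k$. This proves (2).

If $V=V^+$, put $Z_0=Z$ and take any $y\in Y$. Otherwise choose $r\in V\setminus V^+$, let $y$ be its fixed point, and let $Z_0\leq Z$ consist of the elements inverted by $r$. Since $r^2\in K$, we have $z\cdot rz^{-1}r^{-1}\in Z_0$ for each $z\in Z$, and this element has image $2\bar z$. In both cases, the image of $Z_0$ contains $8\Z^k$.

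Let $A\in\GL_k(\Z)$ be congruent to the identity modulo $16$. Lift $\frac12(A-\mathrm{id})$ to a homomorphism $\mu\colon\Z^k\to Z_0$, and put
\[
\sigma(v)=v\,\mu(\bar v)^2,\qquad \sigma(vr)=\sigma(v)\,r\qquad(v\in V^+).
\]
Since $r$ inverts both $\Z^k$ and $Z_0$, this defines a homomorphism. It is the identity on $K$ and induces $A$ on $\Z^k$, so it is an automorphism. A point stabiliser is either $K$ or of the form $\langle K,vr\rangle$. On the latter, $\sigma$ agrees with conjugation by $\mu(\bar v)$.

By the Euclidean algorithm, $\Z^k$ has bases consisting of arbitrarily short translations. So there is a sequence $A_n\in\GL_k(\Z)$ such that the length of $A_n\bar v$ tends to zero for every $v\in V^+$. This remains true if we multiply the sequence on the right by a fixed matrix. After passing to a subsequence, we may therefore assume that all $A_n$ are congruent to the identity modulo $16$. The corresponding automorphisms give (3).
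\end{proof}

\subsection{Seifert pieces}
We first need a lemma on circle bundles.

\begin{lemma}\label{lemma_bundle}
Let $M$ be a circle bundle over a compact connected surface $\Sigma_0$ with nonempty boundary. A finite index subgroup of the mapping class group of $(\Sigma_0,\partial\Sigma_0)$ consists of classes that lift to bundle automorphisms of $M$ equal to the identity over $\partial\Sigma_0$.
\end{lemma}

\begin{proof}
Consider the isomorphism classes of circle bundles over $\Sigma_0$ equipped with an identification with $M$ over $\partial\Sigma_0$. The mapping class group acts on them by pullback, and we must show that $M$ has a finite orbit.

Fix a section of $M$ over $\partial\Sigma_0$. By obstruction theory, each class is determined by two invariants. The first is the double cover $\omega$ formed by the orientations of the fibres, together with its identification over the boundary. It takes finitely many values. The second is the Euler class relative to the section, which lies in the cyclic group $H^2(\Sigma_0,\partial\Sigma_0;\Z^\omega)$. The stabiliser of the first invariant acts on this group by automorphisms, so the Euler class of $M$ has a finite orbit.
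\end{proof}

\begin{lemma}\label{lemma_seifert}
Every piece of Seifert type is shrinkable.
\end{lemma}

\begin{proof}
The piece $Y$ contains a tripod, so $K$ is cyclic by Lemma~\ref{lemma_arcs}. Let $\Sigma$ be the orbifold. As the foliation is arational, a nontrivial element of $\pi_1\Sigma$ fixes at most one point of $Y$. Moreover, each nontrivial point stabiliser in $\pi_1\Sigma$ is the group of a cone point or of a boundary component. This gives (1).

The centraliser of $K$ has index at most two in $V$. It corresponds to a cover of $\Sigma$ on which the lifted foliation is again arational. All leaves there are dense, which gives (2).

For (3), we first work in $\pi_1\Sigma$, following \cite[Section 5]{RS94}. Let $\alpha$ be an arc transverse to the foliation. Cut $\Sigma$ along $\alpha$, along the singular leaves and along the leaves through the ends of $\alpha$, following each leaf until it first meets $\alpha$. This gives a cell decomposition of $\Sigma$ whose number of cells is bounded independently of $\alpha$, and in which all edges outside $\alpha$ have measure zero. There are finitely many such decompositions up to homeomorphism of the orbifold.

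So we can find arcs $\alpha_n$, with measure tending to zero, and homeomorphisms $h_n$ that carry the decomposition for $\alpha_1$ to that for $\alpha_n$. The measure of the image under $h_n$ of any fixed edge loop tends to zero. Hence there are $y_n\in Y$ such that $d(y_n,h_{n*}(b)y_n)\to0$ for every $b\in\pi_1\Sigma$. This property survives precomposition with a fixed homeomorphism. After passing to a subsequence, we may thus take the $h_n$ in any prescribed finite index subgroup of the mapping class group of $\Sigma$.

Let $\Sigma_0$ be obtained from $\Sigma$ by removing an open disc around each cone point, or one open disc if $\Sigma$ is a closed surface. We may assume that the $h_n$ preserve $\Sigma_0$ and are the identity on its boundary. If $K$ is trivial, this proves (3).

Suppose that $K$ is infinite. Let $V_0$ be the pullback of the extension $V\to\pi_1\Sigma$ to the free group $\pi_1\Sigma_0$. Then $V_0$ is the fundamental group of a circle bundle $M\to\Sigma_0$. By Lemma~\ref{lemma_bundle}, we may assume that each $h_n$ lifts to a bundle automorphism equal to the identity on $\partial M$. The induced automorphism of $V_0$ is the identity on $K$ and agrees with an inner automorphism on each boundary subgroup. The kernel of $V_0\to V$ is normally generated by elements of boundary subgroups, so this automorphism descends to $V$. Every point stabiliser in $V$ is either $K$ or the image of a boundary subgroup of $V_0$. This proves (3).
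\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_short_splits}]
By Corollary~\ref{cor_alternative}, we may assume that $T$ is a graph of actions. Since $T$ is not a point, it has a piece. By Proposition~\ref{prop_shrinkable} and Lemmas~\ref{lemma_axial} and~\ref{lemma_seifert}, this piece is simplicial. Lemma~\ref{lemma_simplicial} then gives the splitting.
\end{proof}

\section{An algorithm to detect cyclic splittings}\label{sec_algorithm}

From now on, $G$ is given by a finite presentation and by solutions to its word and cyclicity problems. Note that any finitely presented subgroup, given with its embedding, inherits both solutions and is tame.

\begin{theorem}\label{thm_split}
There is an algorithm that takes such a tame group $G$ and a finite family $\HH$ of finitely generated subgroups, and decides whether $(G,\HH)$ splits.
\end{theorem}

The proof uses the following standard lemma.

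\begin{lemma}\label{lemma_enumerate}
One can enumerate the quotient graphs of groups of all cyclic trees for $G$, with finite presentations of the vertex groups and their embeddings in $G$.
\end{lemma}

\begin{proof}
The vertex groups of such a decomposition are finitely presented, because $G$ and the edge groups are \cite{GL}. List all finite connected graphs with a finite presentation at each vertex and a pair of words for each edge. Form the usual presentation of the fundamental group, and search for an isomorphism with $G$.

Keep those candidates in which each pair of edge words is either empty or represents nontrivial elements of $G$. Since $G$ is torsion-free, the edge maps are then injective, so the candidate is a genuine graph of groups. It is minimal unless some vertex of valence one has the same group as its edge. This can be checked by first testing whether the vertex group is abelian and then computing in its abelianisation.
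\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_split}]
We run two searches in parallel.

The first goes through the decompositions of Lemma~\ref{lemma_enumerate} that have at least one edge, looking for conjugators that take each member of $\HH$ into a vertex group. It halts if and only if $(G,\HH)$ splits.

The second enumerates $\mathcal C(G,\HH)$. The word problem identifies the variables and the pairs in (C6), and the cyclicity problem identifies the pairs in (C5). The elements of $\Aut(G,\HH)$ are listed by searching for mutually inverse endomorphisms together with the required conjugators. At each stage, we use the decidability of the theory of real closed fields to test whether the formulas found so far have a real solution. We halt if they do not.

If the second search halts, then $(G,\HH)$ is rigid by Lemma~\ref{lemma_sound}. If it never halts, then $(G,\HH)$ splits by Lemma~\ref{lemma_compact} and Proposition~\ref{prop_short_splits}. So exactly one of the two searches halts.
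\end{proof}

\section{Constructing a JSJ decomposition}\label{sec_jsj}

In the first two subsections, $G$ is also assumed to be one-ended. A closed surface will always be aspherical, so the torus and the Klein bottle are included.

A vertex of a graph of groups is a \emph{hanging surface} if its group is the fundamental group of a compact hyperbolic surface with boundary, other than a pair of pants, such that each incident edge group is conjugate into a boundary subgroup and each boundary subgroup contains a conjugate of an incident edge group.

\begin{theorem}[\cite{RS97}, {\cite[Theorem 6.5]{GL}}]\label{thm_flexible}
Suppose that $G$ is not the fundamental group of a closed surface. Then each vertex group of a JSJ decomposition of $G$ is universally elliptic or is a hanging surface.
\end{theorem}

The statement in \cite{GL} also allows vertex groups that are virtually $\Z^2$. Such a group $W\neq G$ is universally elliptic. Indeed, otherwise $W$ would act nontrivially on a line in some cyclic tree, and the edge stabilisers of this line would be commensurable with an edge group incident to $W$. Collapsing the other edge orbits would give a universally elliptic tree in which $W$ is not elliptic.

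We also use two facts about surfaces (see \cite[Section 5]{GL}). Each simple closed geodesic in the interior of a hyperbolic surface defines a cyclic splitting, where a one-sided geodesic is replaced by the boundary of a M\"obius band around it. Unless the surface is a pair of pants, every nonperipheral element is hyperbolic in one of these splittings.

\subsection{Terminal trees}

\begin{defn}
A cyclic tree is \emph{terminal} if each vertex group is rigid relative to its incident edge groups.
\end{defn}

\begin{lemma}\label{lemma_terminal}
A terminal tree exists, and one can be found algorithmically.
\end{lemma}

\begin{proof}
Suppose first that $G$ is not a closed surface group, and take a JSJ decomposition. A splitting of a vertex group relative to its incident edge groups extends to $G$. So the universally elliptic vertex groups are rigid.

Cut each hanging surface into pairs of pants and M\"obius bands. The group of a M\"obius band contains an incident edge group with finite index, so it is rigid. The group $\langle a,b\rangle$ of a pair of pants is rigid by Serre's lemma, since $a$, $b$ and $ab$ are elliptic in any relative splitting. The resulting tree is terminal. A closed surface is cut up in the same way, or into an annulus if it is Euclidean.

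To find a terminal tree, go through the list of Lemma~\ref{lemma_enumerate} and apply Theorem~\ref{thm_split} to each vertex group.
\end{proof}

\begin{prop}\label{prop_collapse}
Let $U$ be a terminal tree. Let $U_{jsj}$ be obtained by collapsing the edges of $U$ whose stabilisers are not universally elliptic. Then $U_{jsj}$ is a JSJ tree.
\end{prop}

\begin{proof}
The tree $U_{jsj}$ is universally elliptic by construction. Let $U'$ be any universally elliptic cyclic tree.

We first show that the edge stabilisers of $U$ are elliptic in $U'$, as in \cite[Theorem 2.1]{RS97}. The edge stabilisers of $U'$ are elliptic in $U$, so $U'$ has a minimal refinement that maps equivariantly onto $U$. Each edge stabiliser of $U$ therefore contains an edge stabiliser of this refinement. The latter is elliptic in $U'$, and it is nontrivial because $G$ is one-ended. It thus has finite index in the former, which proves the claim.

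Since $U$ is terminal, its vertex stabilisers are then elliptic in $U'$. Choose an equivariant map from the vertices of $U$ to $U'$. If the ends of an edge have different images, then the stabiliser of this edge fixes an edge of $U'$ and is universally elliptic. So the map factors through $U_{jsj}$, which therefore dominates $U'$.
\end{proof}

\subsection{Identifying surfaces}
Fix a terminal tree $U$ with quotient graph of groups $\Gamma$. It remains to decide which edges to collapse.

Touikan's algorithm \cite{Touikan} decides whether a finitely presented torsion-free group, given with a solution to its word problem, is a nontrivial free product. Iterating it yields a Grushko decomposition. In particular, we can decide whether such a group is free and, if so, find a basis.

In a free group, Whitehead's algorithm \cite[Section I.4]{LS} decides whether a given finite list of conjugacy classes is the list of boundary curves of a compact surface, since only finitely many surfaces have a fundamental group of a given rank. We can therefore decide whether a vertex is a hanging surface: replace the generators of the incident edge groups by their roots, discard repetitions up to conjugacy and inversion, and apply this test.

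\begin{lemma}\label{lemma_closed}
One can decide whether $G$ is a closed surface group.
\end{lemma}

\begin{proof}
If $\Gamma$ has no edge, then $G$ does not split, and so it is not a closed surface group. Otherwise collapse all edges but one. A one-edge cyclic splitting of a closed surface group is dual to a simple closed curve \cite[Theorem 4.12.1]{ZVC}. So $G$ is a closed surface group if and only if each vertex group is free and the generators of its incident edge groups form the list of boundary curves of a compact surface. Annuli and M\"obius bands are allowed here. We have just seen that this is decidable.
\end{proof}

\begin{lemma}\label{lemma_edges}
Suppose that $G$ is not a closed surface group, and let $e$ be an edge of $\Gamma$. The group $G_e$ fails to be universally elliptic if and only if $e$ lies in a connected subgraph $\Delta$ such that collapsing $\Delta$ produces a hanging surface in which $G_e$ is not peripheral. This condition is decidable.
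\end{lemma}

\begin{proof}
If such a subgraph exists, then $G_e$ is hyperbolic in the splitting defined by some simple closed geodesic of the surface. This splitting extends to $G$.

Conversely, suppose that $G_e$ is not universally elliptic. Let $\Delta$ be the component containing $e$ of the union of the edges whose groups are not universally elliptic. By Proposition~\ref{prop_collapse}, the fundamental group of $\Delta$ is a vertex group of a JSJ decomposition. It contains $G_e$, so it is a hanging surface by Theorem~\ref{thm_flexible}. Its boundary subgroups are commensurable with universally elliptic groups. Hence $G_e$ is not peripheral.

There are finitely many subgraphs to test. For each of them, we decide as above whether the collapsed vertex is a hanging surface. Whether $G_e$ is peripheral is then a conjugacy question in a free group.
\end{proof}

\subsection{The main result}

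\begin{theorem}\label{thm_main}
There is an algorithm that takes a finite presentation of a tame group $G$, together with solutions to its word problem and its cyclicity problem, and returns a JSJ decomposition of $G$.
\end{theorem}

\begin{proof}
Suppose first that $G$ is one-ended. Find a terminal tree by Lemma~\ref{lemma_terminal}, and apply Lemma~\ref{lemma_closed}. If $G$ is a closed surface group, then no nontrivial subgroup is universally elliptic, and we return the decomposition with one vertex and no edges. Otherwise we collapse the edges detected by Lemma~\ref{lemma_edges}. The result is a JSJ decomposition by Proposition~\ref{prop_collapse}.

In general, compute a Grushko decomposition of $G$, with a loop for each infinite cyclic factor. Then replace each one-ended factor by its JSJ decomposition. Every cyclic splitting of a free factor extends to $G$, so a subgroup of a factor is universally elliptic in the factor if and only if it is so in $G$. It follows that the resulting graph of groups is a JSJ decomposition of $G$.
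\end{proof}

\section{The case of cube complexes and other groups}\label{sec_examples}

We finish by verifying the hypotheses of Theorem~\ref{thm_main} in the cases announced in the introduction. In a torsion-free group, $\langle g,h\rangle$ is cyclic if and only if $g$ and $h$ commute and $g^b=h^a$ for some $(a,b)\neq(0,0)$. We write $|\cdot|$ for word length.

\begin{lemma}\label{lemma_translation}
Suppose that we are given a solution to the word problem in $G$ and a rational $\varepsilon>0$ such that $|g^n|\geq\varepsilon n$ for all $g\neq1$ and $n\geq1$. Then $G$ is tame, and we can solve its cyclicity problem.
\end{lemma}

\begin{proof}
The group is clearly torsion-free. If $g=c^a$ with $c\neq1$, then $|a|\leq|g|/\varepsilon$. So ascending chains of cyclic subgroups stabilise. The same inequality shows that it suffices to test the relation $g^b=h^a$ for $|a|\leq|g|/\varepsilon$ and $|b|\leq|h|/\varepsilon$.
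\end{proof}

A torsion-free group acting properly and cocompactly on a proper $\cat$ space has solvable word problem, and the translation lengths of its nontrivial elements are bounded away from zero \cite{BH}. So Lemma~\ref{lemma_translation} applies to it.

\begin{proof}[Proof of Corollary~\ref{cor_intro}]
(1) Let $X$ be the cube complex, with $v$ vertices. A maximal tree gives a presentation of $G$ whose generators are edge loops of length at most $2v$. The word problem is solvable, uniformly in $X$, by \cite{NR}. Every nontrivial element of $G$ translates a combinatorial geodesic line in the cubical subdivision of the universal cover \cite{Haglund}. Hence $g^n$ moves every vertex at least $n/2$ in the 1-skeleton of the universal cover, and Lemma~\ref{lemma_translation} applies with $\varepsilon=1/(4v)$.

(2) Write $G=F\rtimes\Z$. This group is torsion-free, and the normal form solves its word problem. The union of an ascending chain of cyclic subgroups either lies in $F$ or embeds in $\Z$, so the chain stabilises. Let $g$ and $h$ be commuting elements, with images $a$ and $b$ in $\Z$. If $a=b=0$, they lie in $F$ and generate a cyclic group. Otherwise they generate a cyclic group if and only if $g^b=h^a$.

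(3) Matrix multiplication solves the word problem. Abelian subgroups of $\GL_n(\Z)$ are finitely generated \cite[Chapter 2]{Segal}, so $G$ is tame. The multiplicative relations between commuting integer matrices can be computed \cite{BBCIL}, which solves the cyclicity problem.

In each case Theorem~\ref{thm_main} applies.
\end{proof}

\begin{remark}
The chain condition excludes the groups $BS(1,n)$ with $|n|\geq2$, and torsion is excluded throughout. We do not know whether either restriction can be lifted. Nor do we know a bound on the size of the certificate in Theorem~\ref{thm_split}, even for square complexes.
\end{remark}

\end{document}
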